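\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=30mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CPbar}{\overline{\mathbb{CP}}{}^2}
\newcommand{\sgn}{\operatorname{sign}}
\newcommand{\SW}{\operatorname{SW}}
\newcommand{\wP}{\widetilde P}
\newcommand{\wM}{\widetilde M}
\newcommand{\wE}{\widetilde E}

\title[An exotic homology projective plane]{Exotic smooth structures on a homology complex projective plane}
\author{Claude}
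\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The known closed definite four-manifolds with exotic smooth structures
have $2$-torsion in their first homology. We construct a closed
four-manifold with the integral cohomology ring of $\CP^2$ which admits
infinitely many smooth structures. Its fundamental group is the binary
icosahedral group. As a consequence, exotic structures also occur with the
cohomology ring of $\#_k\CP^2\#_m(S^1\times S^3)$ for all $k\ge1$ and
$m\ge0$.
\end{abstract}

\maketitle

\section{Introduction}

Every closed, simply connected, positive definite smooth four-manifold is
homeomorphic to some $\#_k\CP^2$ \cite{Do,Fr}. It is a central open problem
whether any of these manifolds has an exotic smooth structure, and the same
question is open for definite manifolds with infinite cyclic fundamental
group. Real structures provide natural candidates. Stipsicz and Szab\'o
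\cite{SSzCS} proved that the quotient of the Cartwright--Steger surface by
complex conjugation is homeomorphic to $\CP^2\#(S^1\times S^3)$, but they
also announced that its smooth structure is the standard one.

The first exotic closed definite four-manifolds were found by Levine, Lidman
and Piccirillo \cite{LLP}. They have $\pi_1\cong\Z/2\Z$ and $b_2=4$, and
they are distinguished by their double covers, which are indefinite.
Stipsicz and Szab\'o \cite{SSz1,SSz2} constructed infinite families and
reduced the Betti number to $b_2=1$. Further fundamental groups were
realized by Baykur, Stipsicz and Szab\'o \cite{BSSz}, by Harris, Naylor and
Park \cite{HNP}, and by Camponovo and Torres \cite{CT}. As far as we know,
all examples found so far have $2$-torsion in $H_1$, so that homology
already separates them from $\#_k\CP^2$ and from $\CP^2\#(S^1\times S^3)$.
In this paper we remove this restriction.

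Let $\Gamma\subset\mathrm{SU}(2)$ be the binary icosahedral group. It is a
perfect group of order $120$, the quotient $\Gamma/\{\pm1\}$ is the
alternating group $A_5$, and $S^3/\Gamma$ is the Poincar\'e homology sphere.

\begin{theorem}\label{thm:main}
There is a closed oriented four-manifold $M$ with $\pi_1(M)\cong\Gamma$ such
that
\begin{enumerate}[label=\textup{(\alph*)}]
\item the ring $H^*(M;\Z)$ is isomorphic to $H^*(\CP^2;\Z)$;
\item $M$ admits infinitely many smooth structures, whose universal covers
are pairwise nondiffeomorphic.
\end{enumerate}
\end{theorem}

By taking connected sums we reach every nonzero definite form permitted by
Donaldson's theorem, as well as the cohomology ring of the real quotient of
the Cartwright--Steger surface.

\begin{corollary}\label{cor:all}
For all $k\ge1$ and $m\ge0$ there is a closed four-manifold with the
integral cohomology ring of $\#_k\CP^2\#_m(S^1\times S^3)$ which admits
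infinitely many smooth structures.
\end{corollary}

\begin{remark}
The smooth structures are detected in a $120$-fold cover. The argument
therefore does not decide whether $\CP^2$ or $\CP^2\#(S^1\times S^3)$ itself
has an exotic structure.
\end{remark}

The manifold $M$ has no connected double cover, so we use a real structure
for only one piece of it. We construct a symplectic four-manifold with a
free antisymplectic involution and an invariant Lagrangian torus, and show
that the quotient $P$ of the torus complement has $\pi_1(P)\cong\Z$. We then
glue $P$ to the product of a circle with a knot exterior in the Poincar\'e
sphere. The universal cover is a twisted version of the link surgery of
Fintushel and Stern \cite{FS}, along a link with sixty components, and its
Seiberg--Witten invariant is computed by the gluing theorem of Taubes
\cite{Ta01}. Varying the knot gives infinitely many diffeomorphism types,
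which fall into finitely many homeomorphism types by a theorem of Hambleton
and Kreck \cite{HK}.

\section{A symplectic four-manifold and its real structure}\label{sec:model}

Our building block is a variant of the genus two surface in $T^4\#\CPbar$
introduced by Akhmedov and Park \cite{AP}. Gluing two copies of a surface
complement to obtain a free involution is an idea from \cite{LLP}; see also
\cite{BSSz}.

\subsection{A surface of genus two}

Let $F$ be a two-torus with an area form $\omega_F$, let $a,b$ be a basis of
$\pi_1(F)$, and let $D\subset F$ be a small disk with center $p$. A suitable
product of two Dehn twists is an area preserving diffeomorphism $\varphi$
which is the identity on $D$ and satisfies $\varphi_*a=b$ and
$\varphi_*b=b-a$. Then
\begin{equation}\label{eq:phi}
 \varphi_*-1=\varphi_*^2,\qquad \varphi_*^2-1\equiv\varphi_*\pmod 2 .
\end{equation}
Let $B$ be the product of a circle with the mapping torus of $\varphi$. We
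write its points as $(u,v,x)$, where $u\in\R/\Z$ is the circle coordinate,
$v\in\R/\Z$ is the base coordinate of the mapping torus, and $x\in F$. The
form $du\wedge dv+\omega_F$ is symplectic, $\chi(B)=\sgn(B)=0$, and
\[
 \pi_1(B)=\langle s\rangle\times\bigl(\pi_1(F)\rtimes\langle t\rangle\bigr).
\]
Here $s$ and $t$ are the loops in the $u$- and $v$-directions, and $t$ acts
by $\varphi_*^{\pm1}$. By \eqref{eq:phi} we have $H_1(B;\Z)\cong\Z^2$.

Choose a smooth map $f\colon F\to\R/\Z$ which vanishes on $D$ and has degree
one on $a$ and degree zero on $b$. Consider
\[
 T_1=\{x=p\},\qquad T_2=\{v=0,\ 2u=f(x)\}.
\]
The surface $T_2$ is a connected double cover of $F$. Both $T_1$ and $T_2$
are symplectic tori of square zero. They meet at $(0,0,p)$ and
$(\frac12,0,p)$, and near these points they look like the coordinate axes of
$\C^2$. Smooth the first intersection point and blow up the second. The
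result is a symplectic surface $\Sigma\subset B\#\CPbar$ of genus two, with
\[
 \Sigma\cdot\Sigma=(T_1+T_2)^2-4=0 .
\]
Let $W$ be the complement of an open tubular neighborhood of $\Sigma$. Then
\[
 \partial W=\Sigma\times S^1,\qquad \chi(W)=3,\qquad \sgn(W)=-1 .
\]

The group $H_1(\Sigma;\Z)$ has a standard basis of simple closed curves. It
consists of $s,t$ on the handle coming from $T_1$, and of $\gamma,b$ on the
handle coming from $T_2$. Here $\gamma$ covers $a$ twice, and $b$ is a lift
of the curve of the same name on $F$. In $\pi_1(B)$ we have
\begin{equation}\label{eq:gamma}
 \gamma=a^2s .
\end{equation}

\begin{lemma}\label{lem:meridian}
Let $\lambda\in\pi_1(W)$ be a meridian of $\Sigma$. The cyclic subgroup
$\langle\lambda\rangle$ is normal, with quotient $\pi_1(B)$. Moreover,
$\lambda$ is the commutator of two elements which map into
$\pi_1(F)\subset\pi_1(B)$.
\end{lemma}

\begin{proof}
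Put $F^\circ=F\setminus\operatorname{int}D$, and let $B^\circ$ be obtained
from $B$ by removing $T_2$ and $\{x\in\operatorname{int}D\}$. It is a
deformation retract of $B\setminus(T_1\cup T_2)$. By van Kampen's theorem,
$\pi_1(W)$ is a quotient of $\pi_1(B^\circ)$: smoothing identifies the two
local meridians at the first intersection point, and blowing up kills their
product at the second.

Take the base point at a small positive value of $v$ in
\[
 C=B^\circ\cap\{x\in\partial D\}
 \cong(T_1\setminus\{\text{two points}\})\times\partial D .
\]
The element $\lambda=[\partial D]$ is central in $\pi_1(C)$. Hence a small
meridian of $T_2$ in $C$, joined to the base point by any path in $C$,
equals $\lambda^{\pm1}$ in $\pi_1(W)$.

The hypersurface $B^\circ\cap\{v=0\}$ is connected, being an interval bundle
over the connected double cover $\{2u=f(x)+\frac12\}$ of $F^\circ$. Its
complement is $S^1\times(0,1)\times F^\circ$. Therefore $\pi_1(B^\circ)$ is
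generated by $s$, by loops $a,b$ in $F^\circ$ with $[a,b]=\lambda^{\pm1}$,
and by one loop $t$ crossing the hypersurface once. We may take $s$ and $t$
in $C$, so they commute with $\lambda$.

Let $w$ be $a$ or $b$. Lift $w$ to a path in $T_2$, push this path off in
the $v$-direction, and join its endpoints to the base point by arcs in the
$u$-direction in $C$. The resulting loop represents $ws^j$ for some $j$.
Sliding a meridian of $T_2$ along the path shows that this loop conjugates
one meridian of $T_2$ in $C$ to another. Thus $w$ normalizes
$\langle\lambda\rangle$ in $\pi_1(W)$, and this subgroup is normal. Killing
the meridian of $\Sigma$ gives $\pi_1(B\#\CPbar)=\pi_1(B)$.
\end{proof}

\subsection{An antisymplectic involution}

We will double $W$ using a reflection of $\Sigma$, chosen to exploit the
fact that $s$ is central in $\pi_1(B)$. The two push-offs of $\gamma$ are
homologous in $\Sigma\setminus\gamma$, and we denote either of them by
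$\gamma$ as well.

\begin{lemma}\label{lem:reflection}
There is an orientation reversing involution $c$ of $\Sigma$, with fixed set
$\gamma$, which has the following property. The group
$\pi_1(\Sigma\setminus\gamma)$ is generated by $s$, by $s^*=c(s)$ and by a
third loop $r$, and
\begin{equation}\label{eq:spine}
 \gamma=\pm(2r-s+s^*)\quad\text{in }H_1(\Sigma\setminus\gamma;\Z).
\end{equation}
\end{lemma}

\begin{proof}
Consider the free involution $g(x,y)=(x+\frac12,-y)$ of $\R^2/\Z^2$. The
circle $\{y=x\}$ meets its image in two points. The two circles cut the
torus into two squares, which are interchanged by $g$. Remove an open disk
from one square and its image from the other, and identify the two boundary
circles by $g$. We get an orientable surface of genus two on which $g$
induces a reflection in the new circle. This circle and $\{y=x\}$ are
disjoint and their union does not separate. Hence we can identify the
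surface with $\Sigma$ so that they become $\gamma$ and $s$.

Now $\Sigma\setminus\gamma$ deformation retracts to $s\cup s^*$. Write
$s=e_1e_2$ and $s^*=f_1f_2$, where $e_1$ and $f_1$ run from the first
intersection point to the second. The fundamental group is generated by
$s$, $s^*$ and $r=e_1f_1^{-1}$. The boundary of a square is the cycle
$\pm(e_1-e_2-f_1+f_2)$, which gives \eqref{eq:spine}.
\end{proof}

By Moser's theorem we may assume, after an isotopy, that $c$ reverses the
area form $\omega_\Sigma$. The hypersurface $\partial W$ has a neighborhood
$\Sigma\times\R/\Z\times(-\delta,\delta)$, with coordinates $(x,\theta,h)$,
on which the symplectic form is $\omega=\omega_\Sigma+dh\wedge d\theta$. The
map
\[
 \iota(x,\theta,h)=\bigl(c(x),\theta+\tfrac12,-h\bigr)
\]
is a free involution of this neighborhood with $\iota^*\omega=-\omega$. Use
it to glue $(W,\omega)$ to a second copy $(W^*,-\omega)$. We obtain a closed
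symplectic manifold
\[
 Z=W\cup W^*,\qquad \chi(Z)=6,\qquad \sgn(Z)=-2 ,
\]
on which $\iota$ extends to a free antisymplectic involution exchanging the
two halves. In particular $\iota$ preserves the orientation.

The torus $T=\gamma\times S^1\times\{0\}$ is Lagrangian and
$\iota$-invariant. Remove an invariant open tubular neighborhood $\nu T$ and
put
\[
 \wP=Z\setminus\nu T,\qquad P=\wP/\langle\iota\rangle .
\]
On the three-torus $\partial\wP$ the involution is a translation, namely a
half turn in $\theta$ combined with a half turn along the meridian of $T$.
Consequently
\begin{equation}\label{eq:P}
 \partial P\cong T^3,\qquad \chi(P)=3,\qquad \sgn(P)=-1 .
\end{equation}

\section{The fundamental group of the torus complement}\label{sec:pi1}

\subsection{The double cover}

\begin{proposition}\label{prop:pi1-cover}
The group $\pi_1(\wP)$ is infinite cyclic, generated by $r$. In this group
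$s=s^*=\gamma=r^{\pm2}$, while $\lambda$ and the elements $a,b$ of either
half are trivial.
\end{proposition}

\begin{proof}
By van Kampen's theorem, $\pi=\pi_1(\wP)$ is the pushout of $\pi_1(W)$ and
$\pi_1(W^*)$ over $\pi_1((\Sigma\setminus\gamma)\times S^1)$. The two halves
have the same meridian $\lambda$, so $\langle\lambda\rangle$ is normal in
$\pi$ by Lemma~\ref{lem:meridian}. The quotient
$\pi'=\pi/\langle\lambda\rangle$ is the pushout of two copies of $\pi_1(B)$
over $\pi_1(\Sigma\setminus\gamma)$.

Let $A\subset\pi'$ be the image of $\pi_1(\Sigma\setminus\gamma)$. The loop
$s$ is central in the first copy of $\pi_1(B)$, and $s^*$ is central in the
second. Since $A$ is generated by $s$, $s^*$ and $r$, it is abelian.

Let $V\subset\pi'$ be the image of $\pi_1(F)$ from the first copy.
Conjugation by $t$ makes $V$ a quotient of the
$\Z[\varphi_*^{\pm1}]$-module $\pi_1(F)$, which is generated by $a$. The
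group $A$ contains $s$, $t$ and $\gamma=a^2s$, so $t$ commutes with $a^2$.
In additive notation, $(\varphi_*-1)(2a)=0$ in $V$. By \eqref{eq:phi} this
gives $2V=0$.

It now follows from \eqref{eq:gamma} that $\gamma=s$ in $A$. Since $c$ fixes
$\gamma$ pointwise, the same argument in the second copy gives
$\gamma=s^*$. Equation \eqref{eq:spine} then yields
$s=s^*=\gamma=r^{\pm2}$, and $A$ is generated by $r$.

In particular $t^2$ is a power of $s$, so it acts trivially on $V$. As
$2V=0$, the second identity in \eqref{eq:phi} shows that $V=0$. The image of
the first copy of $\pi_1(B)$ is thus generated by $s,t\in A$. The same
applies to the second copy, and hence $\pi'=A$.

Since $V=0$, Lemma~\ref{lem:meridian} exhibits $\lambda\in\pi$ as the
commutator of two elements of $\langle\lambda\rangle$. Therefore $\lambda=1$
and $\pi=\pi'$ is generated by $r$. This group is infinite, because its
abelianization is the cokernel of a map
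$H_1(\Sigma\setminus\gamma)\to H_1(B)\oplus H_1(B)$, that is, of a map
$\Z^3\to\Z^4$.
\end{proof}

\subsection{The quotient}

\begin{proposition}\label{prop:pi1}
The group $\pi_1(P)$ is infinite cyclic. The maps
$\pi_1(\partial\wP)\to\pi_1(\wP)$ and $\pi_1(\partial P)\to\pi_1(P)$ are
onto.
\end{proposition}

\begin{proof}
We claim that the meridian of $T$ is an odd power of $r$. Otherwise there is
a homomorphism $\xi\colon\pi_1(Z)\to\Z/2\Z$ with $\xi(r)=1$. Its restriction
to $\Sigma\times\{\mathrm{pt}\}\subset\partial W$ is nonzero, and it
vanishes on $s$, $\gamma$ and $b$ by Proposition~\ref{prop:pi1-cover}. This
restriction is therefore the mod $2$ intersection number with $s$. Arguing
in $W^*$, we see that it is also the mod $2$ intersection number with $s^*$.
But $s+s^*=\gamma\ne0$ in $H_1(\Sigma;\Z/2\Z)$ by \eqref{eq:spine}, a
contradiction.

The image of $\pi_1(\partial\wP)$ thus contains $\gamma=r^{\pm2}$ and an odd
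power of $r$, so it is all of $\pi_1(\wP)$. Since $\partial\wP$ is
connected, $\pi_1(\partial P)\to\pi_1(P)$ is onto as well. Hence $\pi_1(P)$
is abelian and contains $\langle r\rangle$ with index two. It is either
infinite cyclic or $\langle r\rangle\times\Z/2\Z$.

The two simultaneous half turns defining $\iota$ on $\partial\wP$ trace out
a loop in $\partial P$. Its square is the product of $\lambda$ and the
meridian of $T$, which is an odd power of $r$. This excludes
$\langle r\rangle\times\Z/2\Z$.
\end{proof}

\section{The relative Seiberg--Witten invariant}\label{sec:SW}

We first state the gauge theoretic input. For a closed oriented
four-manifold $N$ with $b_2^+(N)>1$, we regard the Seiberg--Witten invariant
as an element $\SW_N$ of the group ring $\Z[H_2(N;\Z)]$, defined up to sign.
Each $\mathrm{spin}^c$ structure with zero-dimensional moduli space
contributes its invariant to the coefficient of the Poincar\'e dual of its
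first Chern class.

Now let $N$ be compact, connected and oriented, with boundary a nonempty
union of three-tori. Call $\varpi\in H^2(N;\R)$ \emph{admissible} if it is
nonzero on every boundary component. For such a class, Taubes \cite{Ta01}
defines an invariant $\SW_N$, again by counting points in zero-dimensional
moduli spaces. It is a formal integral combination of elements of
$H^2(N,\partial N;\Z)\cong H_2(N;\Z)$. With a fixed sign convention for
$\varpi$, it has only finitely many terms on which $\varpi$ lies below any
given bound. It does not change when $\varpi$ is deformed through admissible
classes.

\begin{theorem}[Taubes, Meng--Taubes, \cite{Ta94,Ta01,MT}]\label{thm:Taubes}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $N$ is closed and symplectic with $b_2^+(N)>1$, then the invariant
of its canonical $\mathrm{spin}^c$ structure is $\pm1$.
\item Let $N$ be closed with $b_2^+(N)>1$. Suppose that disjoint separating
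three-tori cut $N$ into pieces $N_i$, and that $\varpi\in H^2(N;\R)$ is
nonzero on each of these tori. Then
\[
 \SW_N=\pm\prod_i (j_i)_*\SW_{N_i},
\]
where $j_i\colon N_i\to N$ is the inclusion and $\SW_{N_i}$ is defined using
$j_i^*\varpi$.
\item Let $L\subset S^3$ be an oriented link with $k\ge2$ components,
meridians $\mu_i$ and multivariable Alexander polynomial $\Delta_L$. Up to
sign and multiplication by a monomial,
\[
 \SW_{S^1\times(S^3\setminus\nu L)}=\Delta_L(y_1^2,\dots,y_k^2),
\]
where $y_i$ is the class of $S^1\times\mu_i$, written multiplicatively.
\end{enumerate}
\end{theorem}

Part (b) is obtained by repeated application of \cite[Theorem~1.1]{Ta01}.

By Proposition~\ref{prop:pi1}, the kernel of
$\pi_1(\partial\wP)\to\pi_1(\wP)$ is the fundamental group of a linear
two-torus in $\partial\wP$. We call it the \emph{null torus}.

\begin{lemma}\label{lem:null}
The group $H_2(\wP;\Z)$ is torsion free, and the kernel of
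$H_2(\partial\wP;\Q)\to H_2(\wP;\Q)$ is spanned by the null torus.
\end{lemma}

\begin{proof}
The torsion of $H_2(\wP)\cong H^2(\wP,\partial\wP)$ is isomorphic to that of
$H_1(\wP,\partial\wP)=0$. By Poincar\'e duality, the kernel in question is
dual to the image of $H^1(\wP;\Q)\cong\Q$ in $H^1(\partial\wP;\Q)$.
\end{proof}

The meridian of $T$ has infinite order in $H_1(\wP)$, so $T$ is rationally
null-homologous in $Z$. Its Lagrangian push-off, however, is essential in
$\wP$. This is an instance of the Lagrangian framing defect of \cite{FSLag},
and it allows us to adapt the constructions of Thurston \cite{Th} and Gompf
\cite{Go}.

\begin{proposition}\label{prop:nonzero}
The invariant $\SW_{\wP}$ is independent of the admissible class, and it is
nonzero.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:null}, the admissible classes form the complement of a
subspace of codimension two in $H^2(\wP;\R)$. This set is connected, which
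proves the first assertion.

Choose coordinates $q_1\in\R/\Z$ along $\gamma$ and $p_1$ across it, with
$\omega_\Sigma=dp_1\wedge dq_1$, and put $q_2=\theta$ and $p_2=h$. Near $T$
we then have $\omega=dp_1\wedge dq_1+dp_2\wedge dq_2$. Let $\psi$ be the
angular coordinate in the $(p_1,p_2)$-plane, so that $(q_1,q_2,\psi)$ are
coordinates on $\partial\wP=T^3$.

A torus $\{\psi=\text{const}\}$ carries the loop $\gamma=r^{\pm2}\ne1$. By
Lemma~\ref{lem:null} it is nonzero in $H_2(\wP;\Q)$. Hence there is a closed
two-form $\eta$ on $\wP$ which on a collar of the boundary equals
\[
 \eta_0=dq_1\wedge dq_2+(c_1\,dq_1+c_2\,dq_2)\wedge d\psi
\]
for some constants $c_1,c_2$.

Form the closed oriented manifold
\[
 N=\wP\cup\bigl(T^3\times[0,1]\bigr)\cup\wP ,
\]
attaching the first copy by the identity and the second by the orientation
reversing map $-\mathrm{id}$ of $T^3$. The middle cylinder together with the
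two collars is a product $T^2\times U$, where $T^2$ has coordinates
$(q_1,q_2)$ and $U$ is an annulus. Since $\eta_0$ is invariant under
$-\mathrm{id}$, the two copies of $\eta$ extend by $\eta_0$ to a closed form
$\eta$ on $N$. The two copies of $\omega$ extend to a closed form $\omega'$
which on $T^2\times U$ equals $dp_1'\wedge dq_1+dp_2'\wedge dq_2$ for some
functions $p_1',p_2'$ on $U$.

Fix $\varepsilon>0$ so small that $(\omega'+\varepsilon\eta)^2>0$ on both
copies of $\wP$. Choose a two-form $\beta$ supported in the interior of $U$
such that $\beta\wedge dq_1\wedge dq_2$ is nonnegative everywhere and
positive on $T^3\times[0,1]$. Then
\[
 (\omega'+\varepsilon\eta+R\beta)^2
 =(\omega'+\varepsilon\eta)^2+2R\varepsilon\,\beta\wedge dq_1\wedge dq_2
\]
is positive on all of $N$ for large $R$. Thus $N$ is symplectic.

We have $\pi_1(N)\cong\Z$, $\chi(N)=12$ and $\sgn(N)=-4$. Hence
$b_2^+(N)=4$, and $\mathrm{spin}^c$ structures on $N$ are determined by
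their Chern classes. Theorem~\ref{thm:Taubes}(a) gives $\SW_N\ne0$. Applying
Theorem~\ref{thm:Taubes}(b) with $\varpi=[\eta]$, we conclude that
$\SW_{\wP}\ne0$.
\end{proof}

\section{Completion of the proof of Theorem~\ref{thm:main}}\label{sec:end}

\subsection{The closed manifolds}

Let $K\subset S^3/\Gamma$ be an oriented knot representing the central
element $-1\in\Gamma$. Denote its exterior by $E$, and let $\mu,\ell$ be a
meridian and a longitude. Let $\sigma$ be the circle factor of
$S^1\times E$.

By Proposition~\ref{prop:pi1}, the group $H_1(\partial P;\Z)$ has a basis
$\rho,\kappa_1,\kappa_2$ such that $\rho$ generates $\pi_1(P)$ and
$\kappa_1,\kappa_2$ are null-homotopic in $P$. Define
\[
 M_K=P\cup(S^1\times E)
\]
using the linear identification of the boundaries given by
\begin{equation}\label{eq:gluing}
 \rho\mapsto\ell,\qquad \kappa_1\mapsto\mu,\qquad
 \kappa_2\mapsto\sigma-2\ell .
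\end{equation}
We choose the sign of $\kappa_1$ so that this map reverses orientation. The
term $-2\ell$ does not affect the fundamental group, but it will make the
lifts of $\sigma\times\mu$ homologically essential in the universal cover.

\begin{proposition}\label{prop:MK}
We have $\pi_1(M_K)\cong\Gamma$, $\chi(M_K)=3$ and $\sgn(M_K)=-1$.
Consequently $M_K$ has the integral cohomology ring of $\CP^2$.
\end{proposition}

\begin{proof}
The group $\pi_1(M_K)$ is obtained from $\langle\sigma\rangle\times\pi_1(E)$
by killing $\mu$ and $\sigma\ell^{-2}$. Killing $\mu$ gives
$\langle\sigma\rangle\times\Gamma$, where $\ell^2=1$. The second relation
then kills $\sigma$. The characteristic numbers follow from \eqref{eq:P} by
additivity. Since $\Gamma$ is perfect, $H_1(M_K;\Z)=0$, and Poincar\'e
duality determines the cohomology ring.
\end{proof}

The preimage of $K$ in $S^3$ is an oriented link $L$ with sixty components,
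each of which covers $K$ twice. Let $\wE$ be its exterior. The map
$\pi_1(P)\to\Gamma$ has image $\{\pm1\}$, and $\wP$ is the only connected
double cover of $P$. The universal cover of $M_K$ is therefore
\begin{equation}\label{eq:cover}
 \wM_K=(S^1\times\wE)\cup\wP_1\cup\dots\cup\wP_{60},
\end{equation}
where each $\wP_i$ is a copy of $\wP$. Let $\mu_i$ be the meridians of $L$,
let $l_{ij}$ for $i\ne j$ be its linking numbers, and put
$y_i=[\sigma\times\mu_i]$.

\begin{lemma}\label{lem:homology}
In $H_2(\wM_K;\Z)$ the classes $y_i$ satisfy $y_1+\dots+y_{60}=0$, and every
relation among them is a multiple of this one. If, for a given $i$, the
numbers $l_{ij}$ with $j\ne i$ are not all equal, then
$H_2(\wP_i;\Z)\to H_2(\wM_K;\Z)$ is injective.
\end{lemma}

\begin{proof}
The groups in the statement are torsion free, so we may use rational
coefficients. Let $\ell_i$ be the lift of $2\ell$ to the $i$th boundary
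component of $\wE$. Then $H_2(\partial\wP_i)$ has the basis
\[
 y_i,\qquad d_i=[\ell_i\times\mu_i],\qquad z_i=[\sigma\times\ell_i].
\]
By \eqref{eq:gluing}, the null torus of $\wP_i$ is spanned by
$\sigma-\ell_i$ and $\mu_i$. Its class is $y_i-d_i$.

Up to one overall sign, the $d_i$ are the oriented boundary components of
$\wE$. Hence $H_2(S^1\times\wE)$ is generated by the $y_i$ and the $d_i$,
subject only to $\sum d_i=0$. By Lemma~\ref{lem:null} and the
Mayer--Vietoris sequence of \eqref{eq:cover}, the kernel of
$H_2(S^1\times\wE)\to H_2(\wM_K)$ is spanned by the classes $y_i-d_i$. This
proves the first assertion.

The same sequence shows that any class in the kernel of
$H_2(\wP_i)\to H_2(\wM_K)$ comes from $\partial\wP_i$. It is therefore a
combination of $y_i$ and $z_i$. Modulo $y_i$ we have
$z_i=\sum_{j\ne i}l_{ij}y_j$. If these coefficients are not all equal, then
$y_i$ and $z_i$ are independent in $H_2(\wM_K)$ by the first assertion.
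\end{proof}

\subsection{The choice of the knot}

Because of the relation among the $y_i$, we need a link whose Alexander
polynomial does not vanish identically on $\{t_1\cdots t_{60}=1\}$. We use a
criterion in terms of linking numbers. It is a multivariable version of the
classical spanning tree formula for the first coefficient of the Conway
polynomial; see \cite{Ho}. For a symmetric array $l=(l_{ij})$ and
$x\in\R^k$, put
\[
 \Theta_l(x)=\sum_{\mathcal T}\ \prod_{\{i,j\}\in\mathcal T}l_{ij}x_ix_j ,
\]
where $\mathcal T$ runs through the trees with vertex set $\{1,\dots,k\}$.

\begin{lemma}\label{lem:trees}
Let $L\subset S^3$ be an oriented link with $k\ge2$ components and linking
numbers $l_{ij}$. If $\Theta_l(x)\ne0$, then
$\Delta_L(e^{\varepsilon x_1},\dots,e^{\varepsilon x_k})\ne0$ for all small
$\varepsilon\ne0$.
\end{lemma}

\begin{proof}
The hypothesis implies that every $x_i$ is nonzero. Let $\chi_\varepsilon$
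be the character of the link group sending $\mu_i$ to $e^{\varepsilon x_i}$.
The kernel of the Alexander matrix evaluated at $\chi_\varepsilon$ is the
space of crossed homomorphisms, that is, of maps $u$ with
$u(gg')=u(g)+\chi_\varepsilon(g)u(g')$. If $\Delta_L$ vanishes at
$\chi_\varepsilon$, this space has dimension at least two. Since $\mu_i$
commutes with the Seifert longitude $\ell_i^0$, every crossed homomorphism
satisfies
\begin{equation}\label{eq:crossed}
 \bigl(\chi_\varepsilon(\mu_i)-1\bigr)\,u(\ell^0_i)
 =\bigl(\chi_\varepsilon(\ell^0_i)-1\bigr)\,u(\mu_i).
\end{equation}

Suppose that $\Delta_L$ vanishes for a sequence of nonzero $\varepsilon$
tending to $0$. Choose a two-plane in each of the corresponding kernels. A
subsequence converges to a two-plane of ordinary homomorphisms $u$. Write
$u(\mu_i)=x_iw_i$ for these. Dividing \eqref{eq:crossed} by $\varepsilon$
and passing to the limit gives
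\[
 \sum_{j\ne i}l_{ij}x_ix_j(w_j-w_i)=0\qquad\text{for all }i .
\]
So the Laplacian of the complete graph with edge weights $l_{ij}x_ix_j$ has
corank at least two. By the matrix-tree theorem its principal minors of size
$k-1$ equal $\Theta_l(x)$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:knot}
There is a knot $K\subset S^3/\Gamma$ representing $-1$ whose preimage $L$
has the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For each $i$, the linking numbers $l_{ij}$ with $j\ne i$ are not all
equal.
\item $\Delta_L$ does not vanish identically on $\{t_1\cdots t_{60}=1\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start with any knot representing $-1$, and let $l^0$ be the array of linking
numbers of its preimage. Index the components by $A_5$, so that the deck
group acts by left translations. Choose two generators of $A_5$, of orders
three and five, and let $\alpha$ be the adjacency matrix of the
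corresponding Cayley graph. This graph is connected and four-valent. A ball
of radius two in it has at most $17$ vertices, so there are two vertices
$i_0,j_0$ at distance at least three.

Put $x_{i_0}=R$, $x_{j_0}=-R-58$ and $x_i=1$ for all other $i$. Then
$\sum x_i=0$. A spanning tree of the Cayley graph with valences $d$ at $i_0$
and $d'$ at $j_0$ contributes $R^d(-R-58)^{d'}$ to $\Theta_\alpha(x)$. The
eight edges at $i_0$ and $j_0$ form a forest, so some spanning tree has
$d=d'=4$. Thus the coefficient of $R^8$ is positive, and we can fix $R$ with
$\Theta_\alpha(x)\ne0$.

For each of the two generators $g$, choose a generic arc in $S^3$ from the
component $L_1$ to the component $L_g$. Push a finger of the knot along the
projection of this arc, and let it end in a positive clasp with the knot.
This does not change the homotopy class. The clasp lifts to two positive
clasps between $L_i$ and $L_{ig}$ for each $i\in A_5$. After doing this $q$
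times for both generators, the array of linking numbers is
$l=l^0+2q\alpha$.

For large $q$, property (a) holds because every vertex has both neighbors
and non-neighbors. Furthermore, $\Theta_l(x)$ is a polynomial in $q$ with
leading coefficient $2^{59}\Theta_\alpha(x)$, so it is nonzero for large
$q$. Since $\sum x_i=0$, Lemma~\ref{lem:trees} gives (b).
\end{proof}

\subsection{Distinguishing the smooth structures}

Fix $K$ and $L$ as in Proposition~\ref{prop:knot}. For $n\ge1$, let
$J_n\subset S^3$ be a twist knot with Alexander polynomial
$nt-(2n-1)+nt^{-1}$, and put $M_n=M_{K\#J_n}$. The universal cover $\wM_n$
has Euler characteristic $360$ and signature $-120$, so $b_2^+(\wM_n)=119$.

\begin{proposition}\label{prop:large}
Some Seiberg--Witten invariant of $\wM_n$ is a nonzero multiple of
$n^{120}$.
\end{proposition}

\begin{proof}
The preimage of $K\#J_n$ is obtained by tying two local copies of $J_n$ into
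each component of $L$. This preserves the linking numbers and multiplies
$\Delta_L$ by $\prod_i\Delta_{J_n}(t_i)^2$.

Choose $\varpi\in H^2(\wM_n;\R)$ to be injective as a homomorphism
$H_2(\wM_n;\Z)\to\R$. By Lemma~\ref{lem:homology} each $y_i$ is nonzero, so
$\varpi$ is nonzero on each of the sixty three-tori in \eqref{eq:cover}.
Theorem~\ref{thm:Taubes} gives, up to sign and a monomial,
\[
 \SW_{\wM_n}=\Delta_L(y_1^2,\dots,y_{60}^2)\cdot
 \prod_{i=1}^{60}\Delta_{J_n}(y_i^2)^2\cdot
 \prod_{i=1}^{60}(j_i)_*\SW_{\wP}.
\]
The first factor is nonzero by Proposition~\ref{prop:knot}(b) and
Lemma~\ref{lem:homology}. The maps $(j_i)_*$ are injective by
Proposition~\ref{prop:knot}(a) and the same lemma. Hence the last sixty
factors are nonzero by Proposition~\ref{prop:nonzero}.

Each factor thus has a unique term on which $\varpi$ is smallest, and the
product of these terms is a term of $\SW_{\wM_n}$. For $\Delta_{J_n}(y_i^2)$
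the coefficient of the smallest term is $n$, and the claim follows.
\end{proof}

The last ingredient is topological.

\begin{theorem}[Hambleton--Kreck, {\cite[Corollary~1.5]{HK}}]\label{thm:HK}
There are only finitely many homeomorphism types of closed oriented
four-manifolds with a given finite fundamental group and a given Euler
characteristic.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:MK} and Theorem~\ref{thm:HK}, infinitely many of
the $M_n$ are homeomorphic to a single manifold $M$. It has fundamental
group $\Gamma$ and satisfies (a).

A closed four-manifold with $b_2^+>1$ has only finitely many nonzero
Seiberg--Witten invariants. Any diffeomorphism between two of the $\wM_n$
preserves orientation, since their signature is nonzero. By
Proposition~\ref{prop:large}, each diffeomorphism type therefore occurs only
finitely often among the $\wM_n$. Passing to a subsequence gives (b).
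\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
For the infinitely many $n$ with $M_n$ homeomorphic to $M$, consider
\[
 M_n'=M_n\#_{k-1}\CPbar\#_m(S^1\times S^3).
\]
These manifolds are homeomorphic to each other and have the required
cohomology ring. The manifold $M_n'$ has the $120$-fold cover
\[
 \wM_n\#_{120(k-1)}\CPbar\#_{120m}(S^1\times S^3).
\]
Blowing up preserves the values of the Seiberg--Witten invariants
\cite{FSblow}. So does a connected sum with $S^1\times S^3$, provided that
the new generator of $H_1$ is inserted into the invariant
\cite[Proposition~2.2]{OSz}. Hence some invariant of this cover, evaluated
on the exterior product of a basis of $H_1/\text{torsion}$, has absolute
value at least $n^{120}$.

On the other hand, a fixed closed smooth four-manifold has only finitely
many $120$-fold covers, and these evaluations are bounded on those with
$b_2^+>1$. Therefore the $M_n'$ represent infinitely many diffeomorphism
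types.
\end{proof}

\end{document}
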